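\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\mE}{\mathcal E}
\newcommand{\mG}{\mathcal G}
\newcommand{\mN}{\mathcal N}
\newcommand{\mC}{\mathcal C}
\newcommand{\mB}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
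\numberwithin{equation}{section}

\begin{document}

\title[Exponentially many harmonic maps]{Exponentially many harmonic maps to spheres and a logarithmic Weyl law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,g)$ be any closed Riemannian manifold of dimension $n\geq 3$, and fix $k\geq 3$. We prove that the number of geometrically distinct stationary harmonic maps $M\to\Sp^k$ of energy at most $\Lambda$ grows at least exponentially in $\Lambda$. These maps have finite Morse index, and they are smooth if $n\leq\min\{k,6\}$. They arise from min-max problems with $p+2$ parameters whose critical values grow only like $\log p$. We determine the asymptotics of these values: they obey a Weyl law in which the volume is replaced by the codimension-two width associated with the complex Ginzburg--Landau functional.
\end{abstract}
\maketitle

\section{Introduction}

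\subsection{Counting harmonic maps}
Harmonic maps are the critical points of the Dirichlet energy
$$E(u)=\frac12\int_M|du|^2\,dv_g .$$
For a target of nonpositive curvature they are the minimizers in homotopy classes found by Eells and Sampson \cite{ES}, and counting them is a problem about fundamental groups. For a round sphere, minimization in $W^{1,2}$ yields only constants, and one turns to min-max methods.

Karpukhin and Stern \cite{KS} proved that every closed manifold $(M^n,g)$ with $n\geq3$ admits a nonconstant stationary harmonic map to $\Sp^k$ of Morse index at most $k+1$, for each $k\geq3$. They also showed that stationary harmonic maps of finite index are locally stable \cite[Section 2.3]{KS}. The regularity theory for stable maps to spheres goes back to \cite{SU,LW}, and its sharp form is due to Li \cite[Theorem 1.1]{Li}. It follows that a stationary harmonic map $u\colon M\to\Sp^k$ of finite index is smooth outside a closed set $\mathrm{Sing}(u)$ with
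\begin{equation}\label{reg}
\dim\mathrm{Sing}(u)\leq n-\min\{k+1,7\}.
\end{equation}

In \cite[Section 1.5]{KS} it is asked how many geometrically distinct harmonic maps $M\to\Sp^k$ there are. When $M$ is a round sphere, symmetry reductions give several infinite families \cite{Sm,BC,CW,Zh,HS}. For general $M$, the known constructions supply only polynomially many energy levels below $\Lambda$. The harmonic maps to great circles give on the order of $\Lambda^{b_1(M)/2}$ maps. Vinokurov's maximizers of higher eigenvalues \cite{Vi} give $O(\Lambda^{n/2})$ levels, with a target dimension that depends on the eigenvalue. We show that the true number is much larger.

Two maps are \emph{geometrically distinct} if they lie in different orbits of $G=O(k+1)\times\mathrm{Isom}(M,g)$. Let $\mN_k(\Lambda)\in\mathbb N\cup\{\infty\}$ be the number of geometrically distinct nonconstant stationary harmonic maps $M\to\Sp^k$ of finite index and energy at most $\Lambda$.

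\begin{theorem}\label{thm:exp}
Let $(M^n,g)$ be a closed connected Riemannian manifold of dimension $n\geq3$. There is $a=a(M,g)>0$ such that for every $k\geq3$ and all sufficiently large $\Lambda$,
$$\mN_k(\Lambda)\geq e^{a\Lambda}.$$
If $\mN_k(\Lambda)$ is finite, then the maps it counts have at least $e^{a\Lambda}$ different energies.
\end{theorem}

No assumption is made on the metric or on the topology of $M$. By \eqref{reg}, all these maps are smooth when $n\leq\min\{k,6\}$. For example, every closed Riemannian $3$-manifold carries exponentially many smooth harmonic maps to $\Sp^3$.

\subsection{A logarithmic Weyl law}
Min-max values with $p$ parameters usually grow like a power of $p$, with a coefficient determined by the volume. This is the case for Laplace eigenvalues and for the volume spectrum of hypersurfaces \cite{LMN}. The sequence behind Theorem \ref{thm:exp} behaves differently. To describe it, consider the Ginzburg--Landau energy
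\begin{equation}\label{gl}
E_\eps(v)=\int_M\frac12|dv|^2+\frac{(1-|v|^2)^2}{4\eps^2}\,dv_g ,
\end{equation}
and set
$$\mG_\eps=\inf_{(v_y)}\max_{y\in S}E_\eps(v_y),\qquad \omega(M,g)=\limsup_{\eps\to0}\frac{\mG_\eps}{\pi|\log\eps|}.$$
Here $S$ is any compact connected surface with boundary $\Sp^1$, not necessarily orientable, and $S\ni y\mapsto v_y\in[W^{1,2}\cap L^4](M,\R^2)$ is any continuous family with $v_y\equiv y$ for $y\in\partial S$. This is the mod $2$ homological version of Stern's construction \cite{St1,St2}, in which $S$ is a disk and the critical points concentrate on a stationary varifold of codimension two. One has $0<\omega<\infty$, and we regard $\omega$ as a codimension-two width of $M$.

\begin{theorem}\label{thm:weyl}
Let $M$ be as above and $k\geq3$. There is a nondecreasing sequence of min-max values $\mE_p$, $p\geq k-1$, with the following properties.
\begin{itemize}
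\item[(i)] Each $\mE_p$ is the energy of a nonconstant stationary harmonic map $M\to\Sp^k$ of index at most $p+2$.
\item[(ii)] If $\mE_p=\mE_{p+q}$ for some $q\geq C(M,k)(1+\mE_p)^{n/2}$, then there are infinitely many geometrically distinct such maps.
\item[(iii)] With $\eps_p=(p^{-1}\log p)^{1/(n-2)}$, we have $\displaystyle\lim_{p\to\infty}\mE_p/\mG_{\eps_p}=1$.
\end{itemize}
In particular,
\begin{equation}\label{rate}
\limsup_{p\to\infty}\frac{\mE_p}{\log p}=\frac{\pi\,\omega(M,g)}{n-2},\qquad
\liminf_{\Lambda\to\infty}\frac{\log\mN_k(\Lambda)}{\Lambda}\geq\frac{n-2}{\pi\,\omega(M,g)} .
\end{equation}
\end{theorem}

\subsection{Harmonic maps to the two-sphere}
The target $\Sp^2$ is excluded in \cite{KS}, because it contains stable minimal two-spheres. A variant of our construction yields an alternative in this case.

\begin{theorem}\label{thm:s2}
For $M$ as above, at least one of the following holds.
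\begin{itemize}
\item[(a)] There is a nonconstant stationary harmonic map $M\to\Sp^2$ that is smooth outside a closed set of dimension at most $n-7$.
\item[(b)] $\mN_3(\Lambda)=\infty$ for some finite $\Lambda$.
\end{itemize}
\end{theorem}

\subsection{Ideas of the proofs}
We apply Lusternik--Schnirelmann theory to the reflection of $\Sp^k$ that fixes a great circle. The constant maps into this circle form a loop. This loop bounds a disk of $\Sp^k$-valued maps of finite energy, whereas a disk of circle-valued maps would have to contain vortices. We consider odd $p$-parameter families of such disks. In local coordinates, the model is $F/|F|$ with
$$F(x)=\big(x_1-y_1,\ x_2-y_2,\ \mathrm{sign}P(x_3)\cdot\dist(x_3,\{\text{roots of }P\})\big),$$
where $P$ ranges over nonzero polynomials of degree at most $p$. The third component fills in the vortex. Since the energy of a vortex is logarithmic in the size of its core, there is room for $p$ parameters at the cost of $O(\log p)$ in energy. A similar effect is visible in Smith's harmonic joins $\Sp^3\to\Sp^3$ of bidegree $(1,p)$ \cite{Sm}.

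Two difficulties arise in showing that different $p$ give different maps. The first is that compactness as $\eps\to0$ holds only for critical points of bounded index, so the usual deformation argument is not uniform in $\eps$. We replace it by a perturbation argument, in the spirit of \cite{Gh}, combined with Sard's theorem. The second is that circle-valued harmonic maps are fixed by the reflection. We show that they can be cut out of a sweepout at the cost of a number of parameters that is polynomial in the energy.

For the Weyl law we compare the two min-max problems directly. A multiscale argument shows that every family with $p$ parameters has a subfamily that is almost circle-valued at scale $\eps_p$. Conversely, we use the heat flow to shrink the cores in a Ginzburg--Landau family, and then fill them in with $p$ parameters.

A reflection of the target was used to produce harmonic maps between spheres by Corlette and Wald \cite{CW}, following Bizo\'n and Chmaj \cite{BC}. The recent papers \cite{Zh,HS} combine odd families with a Ginzburg--Landau penalization. All these works concern equivariant maps from round spheres, and their critical values accumulate at the finite energy of a singular map. Sweepouts built from roots of polynomials, and cohomological arguments of the kind used here, are familiar from \cite{FR,Gu,MN,GG}. Our compactness argument follows the strategy of \cite{KS}, with the test fields of \cite{SU}.

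\subsection{Discussion}
Several questions are not settled here. Theorem \ref{thm:weyl}(iii) concerns energies only, and we do not prove that the harmonic maps themselves concentrate on a minimal submanifold of codimension two. We do not decide which case of Theorem \ref{thm:s2} occurs. In particular, the hypothesis on stable two-spheres in \cite{KS} is not removed. Finally, the symmetry of the target is essential to the method, which says nothing about a generic metric on $\Sp^k$.

\section{Existence of equivariant min-max harmonic maps}\label{sec:minmax}

From now on $M$ is closed and connected, $n\geq3$ and $k\geq3$. We write $\Delta=d^*d$ and omit $dv_g$ from integrals. Unless otherwise indicated, constants $C$ depend only on $M$ and $k$.

A map $u\in W^{1,2}(M,\Sp^k)$ is \emph{stationary harmonic} if it satisfies $\Delta u=|du|^2u$ and $\dv(\frac12|du|^2g-du^*du)=0$ weakly. Its index $\ind_E(u)$ is the index of the form
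$$E''(u)(v,v)=\int_M|dv|^2-|du|^2|v|^2$$
on fields $v\in W^{1,2}\cap L^\infty$ with $\la v,u\ra=0$.

\subsection{The regularized min-max construction}
We consider the energy \eqref{gl} on the Banach space $X=[W^{1,2}\cap L^4](M,\R^{k+1})$, and write
$$V=\frac{1-|u|^2}{\eps^2},\qquad w_\eps=\frac{\eps^2V^2}{4},\qquad e_\eps=\frac12|du|^2+w_\eps .$$
The second variation is
$$E_\eps''(u)(v,v)=\int_M|dv|^2-V|v|^2+2\eps^{-2}\la u,v\ra^2 .$$
Let $\Pi_l$ be the $L^2$ projection onto the eigenfunctions of $\Delta$ with eigenvalue at most $l$, acting on each component, and let $X_l=\Pi_lX$.

Fix $m\in\{1,2\}$. Theorems \ref{thm:exp} and \ref{thm:weyl} use $m=1$, and Theorem \ref{thm:s2} uses $m=2$. Split $u=(u',u'')\in\R^{m+1}\oplus\R^{k-m}$ and let
$$\sigma(u',u'')=(u',-u'').$$
Let $A\cong\Sp^m$ be the set of constant maps $(y,0)$ with $|y|=1$. It is fixed pointwise by $\sigma$.

Denote by $H^*_\sigma$ the Borel cohomology of $\sigma$ with $\Z_2$ coefficients. It is a module over $H^*(\mathbb{RP}^\infty)=\Z_2[\alpha]$. The generator $\theta$ of $H^m(A)$ defines a class in $H^m_\sigma(A)=H^m(A\times\mathbb{RP}^\infty)$. For an invariant set $O\supset A$, let $U=\delta\theta\in H_\sigma^{m+1}(O,A)$ be its coboundary.

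\begin{definition}
A \emph{$p$-sweepout} is a compact $\sigma$-invariant set $Y$ with $A\subset Y\subset X$ such that $U\alpha^p\neq0$ in $H^*_\sigma(O,A)$ for every invariant open set $O\supset Y$. We set
$$\mE_{p,\eps}=\inf_{p\text{-sweepouts }Y}\ \max_YE_\eps,\qquad \mE_p=\lim_{\eps\to0}\mE_{p,\eps}=\sup_{\eps>0}\mE_{p,\eps}.$$
\end{definition}

Every $(p+1)$-sweepout is a $p$-sweepout, so $\mE_p$ is nondecreasing.

\begin{lemma}\label{lem:top}
Sweepouts have the following properties.
\begin{itemize}
\item[(a)] Let $S$ be a compact connected manifold with boundary $\Sp^m$. Let $F\colon S\times\Sp^p\to X$ be continuous, with $F(y,-P)=\sigma F(y,P)$, and with $F(y,P)\equiv(y,0)$ for $y\in\partial S$. Then the image of $F$ is a $p$-sweepout.
\item[(b)] Let $Y$ be a $(p+q)$-sweepout. Let $Z\subset X$ be an invariant open set that maps equivariantly to a free $\Z_2$-complex of dimension less than $q$. Then $Y\setminus Z$ is a $p$-sweepout. In particular, so is $Y\cap\{\ell(u'')=0\}$ for any continuous linear map $\ell$ to $\R^q$.
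\item[(c)] If a $p$-sweepout is a disjoint union of compact invariant sets $Y_1\supset A$ and $Y_2$, then $Y_1$ is a $p$-sweepout.
\item[(d)] There is $c_0(M)>0$ such that $\mE_{p,\eps}\geq c_0$ for $p\geq k-m$ and $\eps\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The class $U\alpha^p$ pulls back to the top class of $(S,\partial S)\times\mathbb{RP}^p$.

(b) The set $Z$ has no fixed points, so it misses $A$. Since $\alpha^q$ vanishes on $Z$, it lifts to $H^*_\sigma(X,Z)$. If $U\alpha^p$ vanished on an invariant neighborhood $O$ of $Y\setminus Z$, it would lift to $H_\sigma^*(X,O)$. Then $U\alpha^{p+q}$ would lift to $H^*_\sigma(X,O\cup Z)$, and so vanish on the neighborhood $O\cup Z$ of $Y$.

(c) For disjoint invariant neighborhoods $O_i$ of $Y_i$ we have
$$H^*_\sigma(O_1\cup O_2,A)=H^*_\sigma(O_1,A)\oplus H^*_\sigma(O_2),$$
and $U=\delta\theta$ lies in the first summand.

(d) If $Y$ is a $p$-sweepout, then $Y\cap\{\int u''=0\}$ is a $0$-sweepout by (b). It is not contained in the open set $\{\int u'\neq0\}$, since $\theta$ extends to that set. Hence $Y$ contains a map $u$ of mean zero, and
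$$E_\eps(u)\geq\int_M\tfrac12\lambda_1(M)|u|^2+\tfrac14(1-|u|^2)^2\geq c_0.\qedhere$$
\end{proof}

\begin{remark}\label{rk:moll}
As in \cite{KS}, it suffices to construct families with $|u|\leq1$ that are continuous in $L^2$ and have bounded energy. Indeed, $e^{-t\Delta}$ turns such a family into one that is continuous in $X$. It commutes with $\sigma$, fixes constants and does not increase $E$. Since $\|e^{-t\Delta}u-u\|_{L^2}^2\leq2tE(u)$, for fixed $\eps$ we get $E_\eps(e^{-t\Delta}u)\leq E_\eps(u)+o(1)$ uniformly as $t\to0$.
\end{remark}

We need critical points of slightly perturbed functionals. By a \emph{bump} we mean a function $\psi=\Psi\circ\Pi_l$, where $\Psi\in C_c^\infty(X_l,[0,1])$ is $\sigma$-invariant. The proof of the next lemma uses a Galerkin scheme, as does \cite{Zh}.

\begin{lemma}\label{lem:crit}
Let $p\geq k-m$ and let $\psi$ be a bump. There is $t_0>0$ such that the following holds for $\eps\leq1$ and $0\leq t\leq t_0$. The functional $J=E_\eps+t\psi$ has a smooth critical point $u$ with $|u|\leq2$, of index at most $d=p+m+1$, at the level $c=\inf_Y\max_YJ$, where $Y$ ranges over $p$-sweepouts.
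\end{lemma}

\begin{proof}
The value $c$ is finite by Lemma \ref{lem:top}(a). Take $t_0<c_0$, so that $c>\max_AJ$. Let
$$c_i=\inf\big\{s>\max_AJ:\ U\alpha^p\neq0\text{ in }H^*_\sigma(X_i\cap\{J<s\},A)\big\}.$$
For such $s$ the compact set $X_i\cap\{J\leq s\}$ is a $p$-sweepout, so $c_i\geq c$. Conversely, let $Y$ be a $p$-sweepout with $\max_YJ<s$. For $\tau$ small and then $i$ large, the equivariant map $\Pi_ie^{-\tau\Delta}$ sends a neighborhood of $Y$ into $X_i\cap\{J<s\}$ and fixes $A$. Hence $c_i\leq s$, and so $c_i\to c$.

On $X_i$ the function $J$ is smooth and proper. By \cite{Wa} it can be approximated in $C^2$ by invariant Morse functions, whose sublevel sets change by attaching equivariant handles. By the Thom isomorphism, a handle of index $j$ has no relative Borel cohomology in degrees below $j$. The class $U\alpha^p$ has degree $d$, so the level at which it becomes nonzero contains a critical point of index at most $d$. In the limit we obtain a critical point $u_i$ of $J|_{X_i}$ with $J(u_i)=c_i$ and index at most $d$.

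A subsequence of $u_i$ converges weakly in $X$, strongly in $L^2$ and almost everywhere. The limit $u$ is a weak solution of
\begin{equation}\label{forced}
\Delta u=\frac{1-|u|^2}{\eps^2}\,u+f,
\end{equation}
where $f=-t\nabla\Psi(\Pi_lu)$. Testing the equations for $u_i$ and $u$ with $u_i$ and $u$ respectively, we find
$$\int_M|du_i|^2+\eps^{-2}|u_i|^4\to\int_M|du|^2+\eps^{-2}|u|^4 .$$
So the convergence is strong, and $J(u)=c$. As $\bigcup X_i$ is dense in $X$, the index bound passes to the limit.

Decrease $t_0$ so that $\|f\|_{C^1}\leq1$. Testing \eqref{forced} with $(|u|-2)_+u/|u|$ gives $|u|\leq2$, and then $u$ is smooth by elliptic regularity.
\end{proof}

\subsection{Convergence to stationary harmonic maps}
For $f=0$ and a slightly different potential, the next result is contained in \cite[Section 2.2]{KS}. Since we need the forcing term, we give a proof.

\begin{proposition}\label{prop:cpt}
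Let $u_j$ be smooth solutions of \eqref{forced} with $\eps=\eps_j\to0$ and $f=f_j\to0$ in $C^1$. Suppose that $|u_j|\leq2$, that $E_{\eps_j}(u_j)\to c<\infty$, and that the forms $E''_{\eps_j}(u_j)+\tau_j\|\cdot\|_{L^2}^2$ have index at most $d$ for some $\tau_j\to0$. Then a subsequence converges in $W^{1,2}$ to a stationary harmonic map $u\colon M\to\Sp^k$ with $E(u)=c$ and $\ind_E(u)\leq d$.
\end{proposition}

\begin{proof}
Write $e_j,w_j,V_j$ for the quantities associated with $u_j$. We may assume that $u_j\rightharpoonup u$ in $W^{1,2}$, and that $e_j\,dv_g\to\mu$ and $w_j\,dv_g\to\nu$ as measures.

By Lemma \ref{lem:app} in the appendix, $\mu$ has a finite $(n-2)$-density at every point. The same lemma shows that the set $\Sigma$ where this density is positive is closed, that the density is bounded away from zero on $\Sigma$, and that $e_j$ is locally uniformly bounded on $M\setminus\Sigma$. Thus $\mathcal H^{n-2}(\Sigma)<\infty$, and so $\Sigma$ has zero capacity \cite[Section 4.7]{EG}.

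\emph{Step 1: convergence away from $\Sigma$.} Here $|u_j|\to1$ locally uniformly. Equation \eqref{forced} gives
$$\tfrac12\eps_j^2\Delta V_j+|u_j|^2V_j=|du_j|^2-\la f_j,u_j\ra .$$
Test this with $\chi^2V_j$, where $\chi\in C_c^\infty(M\setminus\Sigma)$. Since $\eps_j^2V_j^2=4w_j$, we obtain
$$\int_M\chi^2|u_j|^2V_j^2\leq\int_M2w_j|d\chi|^2+\chi^2|V_j|\,(|du_j|^2+2).$$
So $V_j$ is bounded in $L^2_{loc}(M\setminus\Sigma)$. It follows that $\nu(M\setminus\Sigma)=0$ and that $u_j$ is bounded in $W^{2,2}_{loc}$. Hence $u_j\to u$ locally uniformly and in $W^{1,2}_{loc}$ on $M\setminus\Sigma$.

Any weak limit $V$ of $V_j$ satisfies $\Delta u=Vu$, and $|u|=1$ forces $V=|du|^2$. As $\Sigma$ has zero capacity, $u$ is weakly harmonic on all of $M$.

\emph{Step 2: the potential energy vanishes.} By \eqref{mono2}, for every $x$ we have $\int_0^{r_0}r^{1-n}\nu(B_r(x))\,dr<\infty$. Thus $\nu$ has zero $(n-2)$-density everywhere. Since $\mathcal H^{n-2}(\Sigma)<\infty$, we get $\nu(\Sigma)=0$, so $\int w_j\to0$.

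Elliptic estimates on balls of radius $\eps_j$ give $|du_j|\leq C/\eps_j$. Therefore
\begin{equation}\label{small1}
\int_M\big|1-|u_j|^2\big|\,|du_j|^2\leq C\int_Mw_j^{1/2}|du_j|\to0 .
\end{equation}
Testing \eqref{forced} with $(1-|u_j|^2)u_j$, we deduce that
\begin{equation}\label{small2}
2\int_M|\la u_j,du_j\ra|^2\leq\int_M(1-|u_j|^2)|du_j|^2+o(1)\to0 .
\end{equation}

\emph{Step 3: $\mu(\Sigma)=0$.} The columns $b_j^1,\dots,b_j^{k+1}$ of the matrix $b_j=|u_j|^2I-u_j\otimes u_j$ are orthogonal to $u_j$, and
$$|b_j|^2=k|u_j|^4,\qquad|db_j|^2=2|u_j|^2|du_j|^2+(4k-2)|\la u_j,du_j\ra|^2 .$$
Let $\chi\in C^\infty(M,[0,1])$. Evaluate $\int\chi^2V_j|u_j|^4$ by testing \eqref{forced} with $\chi^2|u_j|^2u_j$. Together with \eqref{small1} and \eqref{small2}, this gives
$$\sum_aE''_{\eps_j}(u_j)(\chi b_j^a,\chi b_j^a)\leq\int_M(2-k)\chi^2|du_j|^2+C\chi|d\chi||du_j|+C|d\chi|^2+o(1).$$
Since $k\geq3$, the upper limit of the right-hand side is at most
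\begin{equation}\label{trace}
-\int_M\chi^2\,d\mu+C\int_M|d\chi|^2 .
\end{equation}

Suppose that $\mu(\Sigma)>0$. As $\mu$ has no atoms, $\Sigma$ contains $d+1$ disjoint compact sets of positive measure. They have zero capacity, so there are $d+1$ functions $\chi$ with disjoint supports that make \eqref{trace} negative. For large $j$, each of them provides a negative direction for $E''_{\eps_j}(u_j)+\tau_j\|\cdot\|^2_{L^2}$. This contradicts the index bound.

\emph{Step 4: conclusion.} By the previous steps, $u_j\to u$ in $W^{1,2}(M)$ and $E(u)=c$. Stationarity follows by passing to the limit in \eqref{stress}.

Consider a finite-dimensional space of fields on which $E''(u)$ is negative definite. After multiplying by a cutoff function, we may assume that these fields vanish near $\Sigma$. For such a field $v$, the fields $v_j=v-|u_j|^{-2}\la v,u_j\ra u_j$ converge to $v$ in $W^{1,2}\cap L^\infty$. By Step 1,
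$$E''_{\eps_j}(u_j)(v_j,v_j)=\int_M|dv_j|^2-V_j|v_j|^2\to E''(u)(v,v).$$
So the space has dimension at most $d$.
\end{proof}

\subsection{Locating the harmonic maps}
The next proposition replaces the deformation lemma of Lusternik--Schnirelmann theory.

\begin{proposition}\label{prop:loc}
Let $p\geq k-m$ and suppose that $c=\mE_p$ is finite. Let $\eps_j\to0$, and let $Y_j$ be $p$-sweepouts with $\max_{Y_j}E_{\eps_j}\leq c+o(1)$. Let $Y_\infty$ be the set of subsequential $L^2$ limits of sequences $u_j\in Y_j$. Then $Y_\infty$ contains a stationary harmonic map of energy $c$ and index at most $d=p+m+1$.
\end{proposition}

\begin{proof}
Let $K$ be the set of all limits of sequences that satisfy the hypotheses of Proposition \ref{prop:cpt} with these $c$ and $d$. By Rellich's theorem and a diagonal argument, $K$ and $Y_\infty$ are compact in $L^2$. Both are $\sigma$-invariant.

Suppose that they are disjoint. Then $\Pi_lK$ and $\Pi_lY_\infty$ are disjoint for some $l$. So there is a bump $\psi$ that equals $1$ on an $L^2$ neighborhood of $K$ and vanishes on an $L^2$ neighborhood of $Y_\infty$. In particular $\psi=0$ on $Y_j$ for large $j$.

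Let $c_j(t)$ be the min-max value of $E_{\eps_j}+t\psi$ over $p$-sweepouts. It is continuous in $t$, and for $t\geq0$ and large $j$,
$$\mE_{p,\eps_j}=c_j(0)\leq c_j(t)\leq\max_{Y_j}E_{\eps_j}.$$
Both bounds tend to $c$. Choose $\delta_j\to0$ larger than their difference. Then $t\mapsto c_j(t)-t$ is not constant on $[0,\delta_j]$. The critical values of $E_{\eps_j}$ form a null set by Lemma \ref{lem:sard}. Hence there is $t_j\in[0,\delta_j]$ such that $c_j(t_j)-t_j$ is not a critical value of $E_{\eps_j}$.

Let $u_j$ be the critical point of $E_{\eps_j}+t_j\psi$ given by Lemma \ref{lem:crit}. Proposition \ref{prop:cpt} applies, with $\|f_j\|_{C^1}$ and $\tau_j$ of order $t_j$. So a subsequence of $u_j$ converges to a point of $K$. Along it, $\psi\equiv1$ near $u_j$ for large $j$. Then $u_j$ is a critical point of $E_{\eps_j}$ with value $c_j(t_j)-t_j$, a contradiction.
\end{proof}

\section{Multiplicity of the critical values}

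\subsection{Maps to great circles}
In this subsection and the next, $m=1$. A weakly harmonic map $v$ into a great circle is smooth, and $v^*d\vartheta$ is a harmonic one-form with periods in $2\pi\Z$, where $\vartheta$ is the angle. Hence
\begin{equation}\label{circle}
\|dv\|_{L^\infty}^2\leq C_0E(v)
\end{equation}
for some $C_0=C_0(M)$. Moreover, the set $\mC_c$ of harmonic maps $v=(v',0)$ of energy $c$ is a finite, possibly empty, union of orbits under the rotations of $\R^2$.

\begin{lemma}\label{lem:circle}
Let $c>0$ and $l=C_0c$. There is $\rho>0$ such that every $u\in W^{1,2}(M,\Sp^k)$ with
$$E(u)\leq c,\qquad\Pi_lu''=0,\qquad\dist_{L^2}(u,\mC_c)\leq\rho$$
belongs to $\mC_c$.
\end{lemma}

\begin{proof}
Otherwise there are $u_j\notin\mC_c$ that satisfy the first two conditions and whose distance to $\mC_c$ tends to zero. Pass to a subsequence and rotate $u_j'$, so that a fixed $v$ is a nearest point of $\mC_c$ to every $u_j$. Since $\la u_j-v,v\ra=-\frac12|u_j-v|^2$ and $\Delta v=|dv|^2v$, we have
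$$0\geq2E(u_j)-2E(v)=\int_M|d(u_j-v)|^2-|dv|^2|u_j-v|^2 .$$
Thus a subsequence of $(u_j-v)/\|u_j-v\|_{L^2}$ converges, weakly in $W^{1,2}$ and strongly in $L^2$, to some $\zeta\neq0$ with $\la\zeta,v\ra=0$.

Identify $\R^2$ with $\mathbb C$ and write $\zeta'=i\varphi v'$ with $\varphi$ real. As $v$ is a nearest point, $\int\varphi=0$. In the limit the inequality above becomes
$$\int_M|d\varphi|^2+\int_M|d\zeta''|^2-|dv|^2|\zeta''|^2\leq0 .$$
We have $\Pi_l\zeta''=0$ and $|dv|^2\leq l$, so the second integral is positive unless $\zeta''=0$. Hence $\zeta''=0$ and $\varphi=0$, a contradiction.
\end{proof}

\subsection{The Lusternik--Schnirelmann inequality}
We use the following observation, which holds for both values of $m$.

\begin{lemma}\label{lem:orbits}
Let $K\subset L^2(M,\Sp^k)$ be a finite union of $G$-orbits on which $u''\neq0$. Then there is a continuous linear map $\ell$ from $L^2$ to $\R^{\dim G+1}$ such that $\ell(u'')\neq0$ for all $u\in K$.
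\end{lemma}

\begin{proof}
By compactness, $\Pi_iu''\neq0$ on $K$ for some $i$. The projection $\Pi_i$ commutes with $G$, so $\{\Pi_iu'':u\in K\}$ is a finite union of smooth images of $G$. A generic linear map to $\R^{\dim G+1}$ has no zero on this set.
\end{proof}

\begin{proposition}\label{prop:ls}
Let $p\geq k-1$ and suppose that $\mE_p=\mE_{p+q}=c<\infty$, where $q\geq C(1+c)^{n/2}$. Then there are infinitely many geometrically distinct stationary harmonic maps $M\to\Sp^k$ of energy $c$ and index at most $p+2$.
\end{proposition}

\begin{proof}
Suppose not. Let $K$ be the set of those maps that do not take values in a great circle, and choose $\ell$ for $K$ by Lemma \ref{lem:orbits}. Let $l$ and $\rho$ be as in Lemma \ref{lem:circle}. By Weyl's law for $\Delta$, the conditions
\begin{equation}\label{cuts}
\ell(u'')=0,\qquad\Pi_lu''=0
\end{equation}
amount to at most $C(1+c)^{n/2}\leq q$ linear equations. Take $\eps_j\to0$ and $(p+q)$-sweepouts on which $E_{\eps_j}\leq c+o(1)$. By Lemma \ref{lem:top}(b), their subsets $Y_j$ defined by \eqref{cuts} are $p$-sweepouts.

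Every $L^2$ limit of elements of $Y_j$ is $\Sp^k$-valued, satisfies \eqref{cuts} and has energy at most $c$. By Lemma \ref{lem:circle}, for large $j$ no element of $Y_j$ is at distance exactly $\rho$ from $\mC_c$. The same lemma shows that $A$ is at distance greater than $\rho$ from $\mC_c$. By Lemma \ref{lem:top}(c), we may discard the part of $Y_j$ within distance $\rho$ of $\mC_c$.

Proposition \ref{prop:loc} now gives a stationary harmonic map $u\notin\mC_c$, of energy $c$ and index at most $p+2$, that satisfies \eqref{cuts}. Since $\ell(u'')=0$, it is not in $K$, so it takes values in a great circle. By \eqref{circle},
$$\int_M|du''|^2=\int_M|du|^2|u''|^2\leq l\int_M|u''|^2 .$$
As $\Pi_lu''=0$, this forces $u''=0$. Then $u\in\mC_c$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:s2}}\label{sec:s2}
As in \cite{St1,KS}, compose a bi-Lipschitz triangulation of $M$ with a generic linear projection. This gives a Lipschitz map
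$$\Phi\colon M\to\R^n$$
and a cover of $M$ by finitely many closed \emph{pieces}, each of which is mapped bi-Lipschitzly onto a simplex. We fix $\Phi$ for the rest of the paper.

Take $m=2$ and $k=3$. For $y\in\mathbb B^3$ let $z_y=(\Phi_1,\Phi_2,\Phi_3)+y/(1-|y|)$. The maps $(z_y/|z_y|,0)$ have uniformly bounded energy, and they extend continuously in $L^2$ by the constants $(y,0)$ on the boundary. Regard them as a family that is independent of $P\in\Sp^p$. By Lemma \ref{lem:top}(a) and Remark \ref{rk:moll}, $\Lambda=\sup_p\mE_p$ is finite.

Suppose that $\mN_3(\Lambda)<\infty$. By Proposition \ref{prop:loc}, $\mE_p$ takes finitely many values, so it equals some $c>0$ for all large $p$. Let $K$ be the set of stationary harmonic maps of finite index and energy $c$. If $u''\neq0$ on $K$, choose $\ell$ by Lemma \ref{lem:orbits}. Then Lemma \ref{lem:top}(b) and Proposition \ref{prop:loc} produce $u\in K$ with $\ell(u'')=0$, which is impossible.

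So some $u\in K$ takes values in $\Sp^2$. Its index as a map to $\Sp^k$ is its index as a map to $\Sp^2$ plus $k-2$ times the index of $\Delta-|du|^2$. This is finite for $k=3$, and hence for $k=7$. Now \eqref{reg} gives (a).\qed

\section{Connections to the Ginzburg--Landau width}

In this section $m=1$. A \emph{planar family} is a family $v_y\colon M\to\R^2$, $y\in S$, where $S$ is a compact connected surface with boundary $\Sp^1$ and $v_y\equiv y$ for $y\in\partial S$. We require it to be continuous in $C^0$, to have bounded energy and to satisfy $|v_y|\leq1$. By Remark \ref{rk:moll}, $\mG_\eps\leq\sup_yE_\eps(v_y)$ for every planar family.

\subsection{Filling the cores}

\begin{proposition}\label{prop:fill}
Let $0<h\leq1$ and $0<\eta\leq\frac12$, and let $(v_y)$ be a planar family of $h^{-1}$-Lipschitz maps. Then for every $p$,
$$\mE_p\leq\sup_y\left(\frac{E(v_y)}{(1-\eta)^2}+\frac{C}{h^2}\vol\{|v_y|<1-\eta\}\right)+Cph^{n-2}.$$
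\end{proposition}

\begin{proof}
Let $\xi=\Phi/(\kappa h)$, where $\kappa=\kappa(M)$ is a small constant chosen below. Let $Q_1,Q_2,\dots$ be the unit lattice cubes that meet $\xi(M)$.

Identify $\Sp^p$ with the unit sphere in the space of real polynomials of degree at most $p$. For $P\in\Sp^p$, let $Z_P\subset\mathbb C$ be its set of roots. For $x$ in the interior of $Q_i$, put $t(x)=2i+x_1-\lfloor x_1\rfloor$ and
$$s_P(x)=\mathrm{sign}P(t(x))\cdot\min\big\{\dist(x,\partial Q_i),\ \dist(t(x),Z_P)\big\}.$$
Set $s_P=0$ elsewhere. Then $s_P$ is $1$-Lipschitz and $s_{-P}=-s_P$. By Hurwitz's theorem, $s_P$ depends continuously on $P$.

Let $n_i$ be the number of roots at distance less than $\frac12$ from $[2i,2i+1]$. Then $\sum n_i\leq p$. On $Q_i$, the function $|s_P|$ is at least the distance to a union of $2n+n_i$ hyperplanes of the form $\{x_j=b\}$.

To obtain transversality uniformly in $y$, we add the sawtooth map
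$$\beta(x)=\tfrac18\big(\dist(x_1+x_2,\Z),\ \dist(x_2+x_3,\Z)\big).$$
We claim that if $\Omega\subset Q_i$ is measurable and $v\colon\Omega\to\R^2$ has Lipschitz constant less than a small $\kappa_0(n)$, then for all $j$ and $b$,
\begin{equation}\label{cell}
\int_\Omega\frac{dx}{|v+\beta|^2+(x_j-b)^2}\leq C .
\end{equation}
Indeed, $Q_i$ splits into a bounded number of regions on which $\beta$ is affine. The linear forms $x_1+x_2$, $x_2+x_3$ and $x_j$ are independent for every $j$. So on each region, $(\beta,x_j-b)$ can be completed by $n-3$ coordinates to an affine isomorphism whose linear part belongs to a fixed finite set. After adding $v$ to the first two components, this map is still uniformly bi-Lipschitz. Now \eqref{cell} follows from the local integrability of $|z|^{-2}$ on $\R^3$.

Choose $\kappa$ so that $v_y\circ\xi^{-1}$ has Lipschitz constant less than $\kappa_0$ on the image of each piece. Fix a Lipschitz function $\chi\colon[0,1]\to[0,1]$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,1]$. Define
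$$F=\big(v_y+\chi(|v_y|)\,\beta\circ\xi,\ \ \chi(|v_y|)\,s_P\circ\xi,\ \ 0,\dots,0\big),\qquad u_{y,P}=\frac F{|F|}.$$
Then $|dF|\leq C/h$. We estimate the energy of $u_{y,P}$ in three regions.

Where $|v_y|\geq1-\eta$, we have $F=(v_y,0)$, so $|du_{y,P}|\leq|dv_y|/(1-\eta)$.

Where $\frac14<|v_y|<1-\eta$, we have $|F|\geq\frac18$, so $|du_{y,P}|\leq C/h$.

For the region $\{|v_y|\leq\frac14\}$, call the intersection of a piece with a set $\xi^{-1}(Q_i)$ a \emph{cell}. By \eqref{cell}, the part of this region in one cell carries energy at most $C(1+n_i)h^{n-2}$. In each cell that meets the region, pick a point with $|v_y|\leq\frac14$. The balls of radius $h/5$ about these points lie in $\{|v_y|<\frac12\}$ and have bounded overlap. So there are at most $Ch^{-n}\vol\{|v_y|<\frac12\}$ such cells.

Summing these contributions, we see that $E(u_{y,P})$ is bounded by the right-hand side in the statement. Moreover $F\neq0$ almost everywhere, so $u_{y,P}$ depends continuously on $(y,P)$ in $L^2$. It satisfies $u_{y,-P}=\sigma u_{y,P}$, and it equals $(y,0)$ for $y\in\partial S$. Lemma \ref{lem:top}(a) and Remark \ref{rk:moll} complete the proof.
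\end{proof}

\begin{corollary}\label{cor:log}
We have $\mE_p\leq C\log p$ for $p\geq2$, and $\mG_\eps\leq C|\log\eps|$ for $\eps\leq\frac12$. Here $C$ depends only on $M$.
\end{corollary}

\begin{proof}
We use the family from \cite{St1}. For $y\in\mathbb B^2$ let
$$z_y=(\Phi_1,\Phi_2)+\frac y{1-|y|},\qquad v_y=\frac{z_y}{\max\{|z_y|,\ h\,\mathrm{Lip}(\Phi)\}}.$$
These maps are $h^{-1}$-Lipschitz. Integrating over each piece gives
$$E(v_y)\leq C(1+|\log h|),\qquad\vol\{|v_y|<1\}\leq Ch^2 .$$
Taking $h=\eps$ proves the second bound. For the first, take $h=p^{-1/(n-2)}$ in Proposition \ref{prop:fill}, whose constants do not depend on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp} and of Theorem \ref{thm:weyl}(i) and (ii)]
By Lemma \ref{lem:top}(d) and Corollary \ref{cor:log}, $0<\mE_p<\infty$ for $p\geq k-1$. So (i) follows from Proposition \ref{prop:loc}, and (ii) from Proposition \ref{prop:ls}.

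Suppose that $\mN_k(\Lambda)<\infty$. By (ii), no value in $(0,\Lambda]$ is taken by the sequence $\mE_p$ more than $C(1+\Lambda)^{n/2}$ times. By (i), the maps counted by $\mN_k(\Lambda)$ have at least
\begin{equation}\label{count}
\frac{\#\{p\geq k-1:\ \mE_p\leq\Lambda\}}{C(1+\Lambda)^{n/2}}
\end{equation}
different energies. By Corollary \ref{cor:log}, this exceeds $e^{a\Lambda}$ for large $\Lambda$, with $a>0$ depending only on $M$.
\end{proof}

\subsection{Families with small cores}
To obtain the sharp constant, we need almost optimal planar families for which the volume term in Proposition \ref{prop:fill} is negligible. For a single map we use a covering argument modeled on \cite{BBO}. We then patch different times of the heat flow together.

\begin{proposition}\label{prop:cores}
Let $0<\eta<\frac12$. For all sufficiently small $\eps$ there is a planar family $(\tilde v_y)$ with
$$|d\tilde v_y|\leq\frac C\eps,\qquad E_\eps(\tilde v_y)\leq\mG_\eps+2,\qquad\vol\{|\tilde v_y|<1-\eta\}\leq\eta\,\eps^2|\log\eps| ,$$
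where $C$ does not depend on $\eta$.
\end{proposition}

\begin{proof}
Put $L=|\log\eps|$. Take a family with $E_\eps<\mG_\eps+1$. After truncation and mollification, we may assume that it is a planar family of smooth maps. Let $v_y(t,x)$ be its evolution under
$$\partial_tv+\Delta v=\eps^{-2}(1-|v|^2)v .$$
The solution is continuous in $(y,t,x)$, satisfies $|v|\leq1$, and is constant for $y\in\partial S$. Its energy is nonincreasing, and $\int_0^2\int_M|\partial_tv|^2\leq CL$ by Corollary \ref{cor:log}. For $t\in[1,2]$ and every ball $B_r$ we have
\begin{equation}\label{flow}
|dv|\leq\frac C\eps,\qquad\int_{B_r}e_\eps\leq CLr^{n-2},\qquad\int_M\sup_{t\in[1,2]}|\partial_tv|^2\leq\frac{CL}{\eps^2}.
\end{equation}
The first bound is the parabolic gradient estimate at scale $\eps$. The second is the standard consequence of the monotonicity formula of Chen and Struwe \cite{CS}; see \cite{Co} for the present setting. For the third, note that $(\partial_t+\Delta)|\partial_tv|^2\leq2\eps^{-2}|\partial_tv|^2$. The mean value inequality then gives
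$$|\partial_tv|^2(t,x)\leq C\eps^{-n-2}\int_0^2\int_{B_\eps(x)}|\partial_tv|^2,$$
and we integrate in $x$.

Let $\kappa\in(0,1)$ be a constant depending on $\eta$, chosen in Step 1. Set
$$R=\eps L^{3/\kappa},\qquad I=[1,1+R^2].$$

\emph{Step 1: a good time for each $y$.} Choose $t_y\in I$ such that the measure $\mu=(e_\eps+R^2|\partial_tv_y|^2)\,dv_g$ has mass at most $CL$ at time $t_y$. We work at this time, and let $D_y=\{|v_y|<1-\eta/2\}$. We claim that for each $x\in D_y$ there is $r\in[\eps,R/L]$ with
\begin{equation}\label{goodball}
\int_{B_r(x)}w_\eps\leq\kappa\,\mu(B_r(x)).
\end{equation}

Suppose not, and let $\Theta(r)=r^{2-n}\int_{B_r(x)}e_\eps$. Apply \eqref{mono1} with $f=-\partial_tv_y$. For small $\eps$ and $r\in[\eps,R/L]$ it gives
$$r\Theta'(r)\geq\left(2\kappa-Cr^2-\frac rR\right)r^{2-n}\mu(B_r(x))\geq\kappa\,\Theta(r).$$
Hence $\Theta(R/L)\geq L^2\Theta(\eps)$. The gradient bound gives $\Theta(\eps)\geq c(\eta)>0$. This contradicts the second bound in \eqref{flow}, and the claim follows.

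By \eqref{goodball} and the Besicovitch covering theorem, $\int_{D_y}w_\eps\leq C\kappa L$. On $D_y$ we have $w_\eps\geq\eta^2/(16\eps^2)$. So we can fix $\kappa$ such that
\begin{equation}\label{Dy}
\vol(D_y)\leq\tfrac16\eta\,\eps^2L .
\end{equation}

\emph{Step 2: cutoff functions.} Let $\Omega_y$ be the set of $x$ such that $|v_y(t,x)|<1-\eta/2$ for some $t\in I$. At such a point, either $|v_y(1,x)|<1-\eta/4$ or $R^2\int_I|\partial_tv_y|^2\,dt\geq\eta^2/16$. Hence $\vol(\Omega_y)\leq C(\eta)R^2L$.

Put $\rho=R^2L/\eps$ and $N=R^2L/\eps^2$. Consider a grid of cubes of side $N\rho$ in $\R^n$, and let $W$ be the $\rho$-neighborhood of its walls. By averaging over translations of the grid, we can arrange that
$$\vol(\Omega_y\cap\Phi^{-1}(W))\leq C\vol(\Omega_y)/N\leq C(\eta)\eps^2 .$$
Enumerate the cubes $Q_i$ that meet $\Phi(M)$, and let $\varphi_i=(1-\dist(\Phi,Q_i)/\rho)_+$. Concatenate the paths
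$$[0,1]\ni s\mapsto\max\{\varphi_1,\dots,\varphi_{i-1},s\varphi_i\}.$$
This gives a path $\chi^y_s$, $s\in[0,1]$, from the function $0$ to the function $1$, with $|d\chi^y_s|\leq C/\rho$. The set $\{0<\chi_s^y<1\}$ is contained in $\Phi^{-1}(W\cup Q_i)$ for a single $i$. Since $N\rho$ is $\eps$ times a power of $L$ and $n\geq3$, we have $(N\rho)^n\leq\eps^2$ for small $\eps$. Thus
\begin{equation}\label{seam}
\vol\big(\Omega_y\cap\{0<\chi^y_s<1\}\big)\leq C(\eta)\eps^2\quad\text{for all }s .
\end{equation}

\emph{Step 3: patching.} Triangulate $S$ so finely that $|v_y-v_z|<\eta/2$ on $I\times M$ whenever $y$ and $z$ lie in a common simplex. We define functions $\tau_y\colon M\to I$ by induction on skeleta. At a vertex $b$, let $\tau_b\equiv t_b$. On a simplex with barycenter $b$, write $y=(1-s)z+sb$ with $z$ in the boundary, and set
$$\tau_y=(1-\chi^b_s)\,\tau_z+\chi^b_s\,t_b .$$
Then $\tau_y$ depends continuously on $y$, and $|d\tau_y|\leq CR^2/\rho=C\eps/L$. Define
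$$\tilde v_y(x)=v_y(\tau_y(x),x).$$
Parabolic estimates give $|\partial_tv|\leq C\eps^{-2}$, so $|d\tilde v_y|\leq C/\eps$.

To bound the energy, integrate the identity $\partial_te_\eps=\dv\la\partial_tv,\nabla v\ra-|\partial_tv|^2$ over $\{1\leq t\leq\tau_y(x)\}$. The divergence term contributes $-\int_M\la\partial_tv,dv(\nabla\tau_y)\ra$, evaluated on the graph of $\tau_y$. This cancels the cross term in $\frac12|d\tilde v_y|^2$. By \eqref{flow},
$$E_\eps(\tilde v_y)\leq E_\eps(v_y(1,\cdot))+\frac12\int_M|d\tau_y|^2\sup_I|\partial_tv_y|^2\leq\mG_\eps+1+\frac CL .$$

Finally, the definition of $\tau_y$ involves at most three barycenters $b$ and two cutoff functions. If $|\tilde v_y(x)|<1-\eta$, then $x\in\Omega_b$ for each of these $b$. Either one of the cutoffs lies strictly between $0$ and $1$ at $x$, or else $\tau_y(x)=t_b$ for one such $b$, in which case $x\in D_b$. The volume bound now follows from \eqref{Dy} and \eqref{seam}.
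\end{proof}

For $0<\eta<\frac12$, fix a smooth $(1+2\eta)$-Lipschitz map $\pi_\eta$ from $\R^2$ to the closed unit disk such that $\pi_\eta(z)=z/|z|$ for $|z|\geq1-\eta$.

\begin{corollary}\label{cor:slow}
For fixed $K>0$, we have $\mG_{K\eps}=\mG_\eps+o(|\log\eps|)$ as $\eps\to0$.
\end{corollary}

\begin{proof}
It suffices to treat $K<1$. The planar family $\pi_\eta\circ\tilde v_y$ shows that for small $\eps$,
$$\mG_\eps\leq\mG_{K\eps}\leq(1+2\eta)^2(\mG_\eps+2)+K^{-2}\eta|\log\eps| .$$
Since $\mG_\eps\leq C|\log\eps|$ and $\eta$ is arbitrary, the claim follows.
\end{proof}

\subsection{The lower bound}
Making all averages of $u''$ vanish at scale $h$ would cost about $h^{-n}$ parameters. Only about $h^{2-n}$ of these averages can differ appreciably from those at the next scale, and this leads to the correct exponent.

\begin{proposition}\label{prop:lower}
Let $0<\eta<\frac12$, $0<h<\diam M$ and $\Lambda\geq\mE_p+1$. If $p\geq C\Lambda\eta^{-2}h^{2-n}$, then
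$$\mG_{h/\eta}\leq(1+C\eta)\Lambda .$$
\end{proposition}

\begin{proof}
Let $Y$ be a $p$-sweepout on which $E_h<\Lambda$. Put $r_j=2^jh$ and $\eta_j=2^{-j/4}\eta$ for $0\leq j\leq J$, where $J$ is the first index with $r_J>\diam M$. Let $\mB_j$ be the cover of $M$ by balls of radius $r_j$ centered at a maximal $r_j$-separated set, so that $\mB_J=\{M\}$. Write $u''_B$ for the average of $u''$ over a ball $B$.

For $B\in\mB_j$ with $j<J$, choose $\hat B\in\mB_{j+1}$ containing the center of $B$. By the Poincar\'e inequality and bounded overlap,
$$\sum_{B\in\mB_j}|u''_B-u''_{\hat B}|^2\leq C\Lambda r_j^{2-n}\qquad\text{for }u\in Y .$$
Let $N_j=\lceil C\Lambda r_j^{2-n}\eta_j^{-2}\rceil$ with $C$ large. Then for $u\in Y$,
\begin{equation}\label{sparse}
\max_{B\in\mB_{j+1}}|u''_B|\leq\eta_{j+1}\quad\Longrightarrow\quad\#\{B\in\mB_j:|u''_B|\geq\eta_j\}\leq N_j .
\end{equation}

Let $Z_j$ be the invariant open set of all $u\in X$ such that $|u''_B|\geq\eta_j$ for at most $N_j$ balls $B\in\mB_j$, and $|u''_B|>\eta_j$ for at least one. On $Z_j$, the odd map
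$$u\mapsto\big((|u''_B|-\eta_j)_+\,u''_B\big)_{B\in\mB_j}$$
is nonzero and has at most $(k-1)N_j$ nonzero coordinates. After normalization, it takes values in the skeleton of dimension $(k-1)N_j-1$ of the boundary of a cross-polytope.

Since $n\geq3$, we have $\sum_j(k-1)N_j\leq C\Lambda\eta^{-2}h^{2-n}\leq p$. By Lemma \ref{lem:top}(b), the set $Y'=Y\setminus\bigcup_jZ_j$ is a $0$-sweepout.

Let $u\in Y'$. Since $u\notin Z_J$, we have $|u''_M|\leq\eta_J$. Downward induction using \eqref{sparse} gives $|u''_B|\leq\eta_j$ for all $j$ and all $B\in\mB_j$. The case $j=0$ and the Poincar\'e inequality yield
$$\int_M(|u''|-\eta)_+^2\leq Ch^2\Lambda .$$
We also have $\int_M(1-|u|)^2\leq4h^2\Lambda$, and
$$1-|\pi_\eta(u')|\leq2(1-\eta-|u'|)_+\leq2\big|1-|u|\big|+2(|u''|-\eta)_+ .$$
Consequently $\pi_\eta\circ u'$ belongs to the open set
$$\mathcal O=\{v\in[W^{1,2}\cap L^4](M,\R^2):\ E_{h/\eta}(v)<(1+C\eta)\Lambda\}.$$

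Suppose that the circle $A$ were nonzero in $H_1(\mathcal O;\Z_2)$. Then $\theta$ would extend to $\mathcal O$. Pulling back by the invariant continuous map $u\mapsto\pi_\eta\circ u'$, we could extend $\theta$ to a neighborhood of $Y'$. Then $U=\delta\theta$ would vanish on that neighborhood, which is impossible. So $A$ bounds mod $2$ in $\mathcal O$. It therefore bounds a continuous map of a compact connected surface into $\mathcal O$, which proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weyl}}
It remains to prove (iii) and \eqref{rate}. Note that $p\,\eps_p^{n-2}=\log p$ and $(n-2)|\log\eps_p|\sim\log p$. Fix $\eta\in(0,\frac12)$ and let $p$ be large.

Apply Proposition \ref{prop:fill} to the family given by Proposition \ref{prop:cores} for $\eps=\eta\eps_p$, with $h=\eps/C$. This gives
$$\mE_p\leq\mG_{\eta\eps_p}+C\eta\log p .$$
Next, $\Lambda=\mE_p+1$ is at most $C\log p$. So Proposition \ref{prop:lower} applies with $h=K\eps_p$ for a constant $K=K(\eta)$, and gives
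$$\mG_{K\eps_p/\eta}\leq\mE_p+C\eta\log p .$$
Using Corollary \ref{cor:slow} and letting $\eta\to0$, we conclude that
\begin{equation}\label{final}
\mE_p=\mG_{\eps_p}+o(\log p).
\end{equation}

To deduce (iii), we need $\liminf_{\eps\to0}\mG_\eps/|\log\eps|>0$. The argument of \cite[Section 3]{St1} applies to our families, and we recall it. Restricting maps to a ball in $M$ and reflecting shows that $\mG_\eps(M)\geq c\,\mG_\eps(\Sp^n)$ for some $c>0$. Every family contains a map of mean zero, so $\mG_\eps(\Sp^n)$ is positive, and it is a critical value by the min-max principle. By \cite[Lemma 3.1]{St1}, on a closed manifold with $b_1=0$ the positive critical values of $E_\eps$ on $\R^2$-valued maps are at least $c|\log\eps|$ for small $\eps$. This proves (iii), and also that $\omega>0$.

Since $\mG_\eps$ is monotone in $\eps$ and $\eps_{p+1}/\eps_p\to1$, the first part of \eqref{rate} follows from \eqref{final}. The second part then follows from \eqref{count}.\qed

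\section{Appendix}

\subsection{Monotonicity and small energy regularity with a forcing term}
Let $u$ be a smooth solution of \eqref{forced}. A direct computation gives
\begin{equation}\label{stress}
\dv(e_\eps g-du^*du)=\la f,du\ra .
\end{equation}
The tensor on the left has trace $(n-2)e_\eps+2w_\eps$ and is bounded above by $e_\eps g$. Pair \eqref{stress} with $\frac12\nabla\dist(x,\cdot)^2$ on $B_r=B_r(x)$. For $r\leq r_0(M)$ we obtain
\begin{equation}\label{mono1}
r\frac d{dr}\left(r^{2-n}\int_{B_r}e_\eps\right)\geq r^{2-n}\int_{B_r}\big(2w_\eps-Cr^2e_\eps-r|f||du|\big).
\end{equation}

\begin{lemma}\label{lem:app}
Suppose that $\|f\|_{C^1}\leq1$, and put $\tilde e=1+e_\eps$. Then for $r\leq r_0$,
\begin{equation}\label{mono2}
\frac d{dr}\left(e^{Cr^2}r^{2-n}\int_{B_r}\tilde e\right)\geq2r^{1-n}\int_{B_r}w_\eps .
\end{equation}
Moreover, there is $\eta_0(M)>0$ such that if $2r\leq r_0$ and $r^{2-n}\int_{B_{2r}}\tilde e<\eta_0$, then $\tilde e\leq r^{-2}$ on $B_{r/2}$.
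\end{lemma}

\begin{proof}
Replacing $e_\eps$ by $\tilde e$ on the left of \eqref{mono1} adds at least $r^{2-n}\int_{B_r}(2-Cr^2)$ to the right. Since $r|f||du|\leq2+r^2e_\eps$, this proves \eqref{mono2}.

The Bochner formula reads
\begin{align*}
-\Delta e_\eps={}&|\nabla du|^2+\la\mathrm{Ric},du^*du\ra+\eps^2|dV|^2-\la df,du\ra\\
&+V^2|u|^2-2V|du|^2+V\la f,u\ra .
\end{align*}
We have $|V\la f,u\ra|\leq\frac12V^2|u|^2+\frac12$. Where $|u|\geq\frac12$, Young's inequality gives $2|V||du|^2\leq\frac12V^2|u|^2+Ce_\eps^2$. Where $|u|<\frac12$, the same bound holds because $|V|\leq Ce_\eps$. Hence $\Delta\tilde e\leq C\tilde e^2$.

As recorded in the remark at the end of \cite[Section 5.2]{KS}, this differential inequality and the monotonicity \eqref{mono2} imply the small energy estimate for any smooth nonnegative function $\tilde e$.
\end{proof}

\subsection{Critical values of the Ginzburg--Landau energy}

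\begin{lemma}\label{lem:sard}
For fixed $\eps\leq1$, the critical values of $E_\eps$ on $X$ form a set of measure zero.
\end{lemma}

\begin{proof}
Critical points are smooth, as in Lemma \ref{lem:crit}. They are the zeros of the smooth Fredholm map $u\mapsto\Delta u-\eps^{-2}(1-|u|^2)u$ from $W^{s+2,2}$ to $W^{s,2}$, for any fixed integer $s>n/2$. By the Lyapunov--Schmidt reduction, the zeros near a given one lie in a finite-dimensional smooth submanifold. They are critical points of the restriction of $E_\eps$ to this submanifold, so their values form a null set by Sard's theorem. Countably many such neighborhoods cover the critical set.
\end{proof}

\begin{thebibliography}{BBO}

\bibitem[BBO]{BBO} F. Bethuel, H. Brezis and G. Orlandi, \emph{Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions}, J. Funct. Anal. 186 (2001).

\bibitem[BC]{BC} P. Bizo\'n and T. Chmaj, \emph{Harmonic maps between spheres}, Proc. Roy. Soc. London Ser. A 453 (1997).

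\bibitem[CS]{CS} Y. Chen and M. Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. 201 (1989).

\bibitem[Co]{Co} A. Colinet, \emph{Structural descriptions of limits of the parabolic Ginzburg--Landau equation on closed manifolds}, arXiv:2107.13582.

\bibitem[CW]{CW} K. Corlette and R. M. Wald, \emph{Morse theory and infinite families of harmonic maps between spheres}, Comm. Math. Phys. 215 (2001).

\bibitem[ES]{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964).

\bibitem[EG]{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem[FR]{FR} E. R. Fadell and P. H. Rabinowitz, \emph{Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems}, Invent. Math. 45 (1978).

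\bibitem[GG]{GG} P. Gaspar and M. A. M. Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem[Gh]{Gh} N. Ghoussoub, \emph{Duality and Perturbation Methods in Critical Point Theory}, Cambridge University Press, 1993.

\bibitem[Gu]{Gu} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).

\bibitem[HS]{HS} \emph{Harmonic self-maps of round spheres in every degree}, preprint, arXiv:2612.28851.

\bibitem[KS]{KS} M. Karpukhin and D. Stern, \emph{Existence of harmonic maps and eigenvalue optimization in higher dimensions}, Invent. Math. 236 (2024). Section numbers refer to arXiv:2207.13635.

\bibitem[Li]{Li} X. Li, \emph{Optimal regularity of stable harmonic maps to spheres}, arXiv:2608.20272.

\bibitem[LW]{LW} F.-H. Lin and C.-Y. Wang, \emph{Stable stationary harmonic maps to spheres}, Acta Math. Sin. (Engl. Ser.) 22 (2006).

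\bibitem[LMN]{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).

\bibitem[MN]{MN} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).

\bibitem[SU]{SU} R. Schoen and K. Uhlenbeck, \emph{Regularity of minimizing harmonic maps into the sphere}, Invent. Math. 78 (1984).

\bibitem[Sm]{Sm} R. T. Smith, \emph{Harmonic mappings of spheres}, Amer. J. Math. 97 (1975).

\bibitem[St1]{St1} D. Stern, \emph{A natural min-max construction for Ginzburg--Landau functionals}, arXiv:1612.00544.

\bibitem[St2]{St2} D. Stern, \emph{Energy concentration for min-max solutions of the Ginzburg--Landau equations on manifolds with $b_1(M)\neq0$}, arXiv:1704.00712.

\bibitem[Vi]{Vi} D. Vinokurov, \emph{Maximizing higher eigenvalues in dimensions three and above}, arXiv:2506.09328.

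\bibitem[Wa]{Wa} A. G. Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969).

\bibitem[Zh]{Zh} H. Zhang, \emph{Harmonic representatives of prescribed degree on round spheres}, arXiv:2612.31248.

\end{thebibliography}

\end{document}
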